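\documentclass[10pt]{amsart}
\usepackage{times,amsmath,amssymb,booktabs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\R}{\mathbb R}
\newcommand{\vertiii}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Linear Elasticity in Almost Linear Time]{Solving Hybridized Linear Elasticity in Almost Linear Time on Arbitrary Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solver of almost linear complexity is constructed for the hybridized mixed method for linear elasticity with symmetric stress elements on the barycentric refinement. On a quasi-uniform mesh with $N$ simplices in any fixed dimension, it takes $N^{1+o(1)}$ arithmetic operations. For compressible materials, this bound is independent of the shape and topology of the domain, the boundary conditions, and the jumps of the shear modulus. Local refinement costs only a logarithmic factor. For the traction problem with bounded jumps, the bound is also uniform in the incompressible limit. For well-shaped trusses, the exponents $5/4$ in two dimensions and $5/3$ in three dimensions are both lowered to $1+o(1)$. The main tool is a recursive reduction of networks of rigid motions to scalar graph Laplacians.
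\end{abstract}
\maketitle

\section{Introduction}
In this paper, we show that the equations of linear elasticity, discretized by hybridizable symmetric stress elements, can be solved in almost linear time on arbitrary domains. Such elements were found on the barycentric refinement in two dimensions in~\cite{JM,ADG}, and at the lowest order in higher dimensions in~\cite{Krizek,GGL}. Chen and Huang~\cite{CH} obtained them for all degrees and dimensions; see~\cite{GH} for related complexes. Since they have no vertex degrees of freedom (DoFs), hybridization~\cite{AB} turns the mixed method into a symmetric positive definite system. Its practical purpose is to make the solution cheap, and we ask how cheap it can be.

On a fixed domain with moderate coefficients, optimal multilevel solvers for mixed elasticity are available~\cite{CHH,GWX}. Their bounds depend on the Korn constant of the domain and on the jumps of the material. These quantities are large for foams, lattices, slender frames and composites, whose geometry may need as many elements as the whole mesh. For example, on a cantilever made of $N$ elements of unit size, preconditioning by the vector Laplacian leaves a condition number of order $N^2$. Spectral coarse spaces~\cite{GenEO} control the number of iterations, but leave a coarse problem whose cost is not controlled.

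For scalar diffusion, Boman, Hendrickson and Vavasis~\cite{BHV} removed all dependence on the domain and on the jumps by a reduction to the graph Laplacian solver of Spielman and Teng~\cite{ST}. The reduction fails for elasticity, because the element matrices annihilate rotations as well as constants. Using ideas of Shklarski and Toledo~\cite{ShT}, Daitch and Spielman~\cite{DS} reached the exponent $5/4$ for well-shaped planar trusses. Kyng, Peng, Schwieterman and Zhang~\cite{KPSZ} reached $5/3$ for spatial trusses composed of boundedly many convex pieces of bounded aspect ratio. Without geometric restrictions, truss systems are as hard as general sparse linear systems~\cite{KZ}. The solver for connection Laplacians~\cite{KLPSS} requires orthogonal transport along the edges, and the transport of a rigid motion is not orthogonal.

Table~\ref{tab} compares these results with ours. To our knowledge, no bound $N^{1+o(1)}$ valid for arbitrary domains was known, even for a homogeneous material in the plane.

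\begin{table}[htbp]
\centering
\caption{Cost for compressible materials on shape regular, quasi-uniform meshes, up to logarithmic factors. Here $\omega$ is the exponent of matrix multiplication.}\label{tab}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}ccccc@{}}
\toprule
\textbf{Refs} & $\R^d$ & \textbf{Domain} & \textbf{Jumps} & \textbf{Operations}\\
\midrule
Multilevel~\cite{CHH,GWX} & 2D, 3D & fixed & bounded & $N$\\
Nested dissection~\cite{LRT,MTTV} & $d$D & arbitrary & arbitrary & $N^{\omega(d-1)/d}$\\
Trusses~\cite{DS} & 2D & arbitrary & bounded & $N^{5/4}$\\
Trusses~\cite{KPSZ} & 3D & few convex pieces & bounded & $N^{5/3}$\\
New, trusses & $d$D & arbitrary & bounded & $N^{1+o(1)}$\\
New, hybridized & $d$D & arbitrary & arbitrary & $N^{1+o(1)}$\\
\bottomrule
\end{tabular}
\end{table}

Let $\mathcal T_H$ be a quasi-uniform mesh that resolves the domain and the shear modulus $\mu$. Let $\mathcal T_h$ be any shape regular refinement of it with $N$ simplices, possibly $\mathcal T_H$ itself. Our main result, Theorem~\ref{thm:main}, computes the discrete stress and displacement to relative accuracy $\epsilon$ in
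\[
N\,e^{O(\sqrt{\log N\log\log N})}\,\sqrt{\gamma\,\bigl(1+\log(H/h_{\min})\bigr)}\;\log^2(\gamma/\epsilon)
\]
operations. One may always take $\gamma=\max(1+d\lambda/(2\mu))$, which involves only the Poisson ratio. For the traction problem one may also take $\gamma=d\,\mu_{\max}/\mu_{\min}$, for every $\lambda\in[0,\infty]$. The implied constant depends only on the dimension, the degree, and the regularity constants of the meshes.

The proof reduces the hybridized system to a network with one rigid motion $p_u$ at each node $x_u$, edges of length at most $r$, and the energy
\begin{equation}\label{eq:intro}
\sum_{(u,v)}w_{uv}\Bigl(|(p_u-p_v)(x_u)|^2+r^2|\nabla(p_u-p_v)|^2\Bigr),\qquad w_{uv}>0.
\end{equation}
The absence of vertex DoFs is what makes this possible for arbitrary jumps: elements interact only through faces, and a face transmits both force and moment.

The new step is to replace $r$ by $sr$, that is, to stiffen all joints against rotation. This is paid for by $O(s)$ Chebyshev steps. In return, all joints in a cube of side $sr$ can be moved to its center, and there the energy decouples into scalar graph Laplacians. Their interior nodes can be eliminated with little fill~\cite{KS,DKPRS}, and a well placed grid of cubes cuts only a fraction $d/s$ of the edges. What remains is again of the form~\eqref{eq:intro} and is smaller by almost the factor $s$, which balances the number of steps.

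Several ingredients are borrowed. Recursive Chebyshev preconditioning goes back to~\cite{AV,ST}, and trading few levels against a polylogarithmic loss per level is as in~\cite{Cohen}. The placement of the grid is the shifting argument of~\cite{HM}, and the passage to locally refined meshes follows iterative substructuring~\cite{TW}. As in the works on graph Laplacians, the algorithm is randomized and is analyzed in exact arithmetic. We make no claim about its speed at practical sizes.

Section~\ref{sec:pre} collects the elements and the known tools. Networks are treated in Section~\ref{sec:net}, and the hybridized system is reduced to a network in Section~\ref{sec:hyb}. Section~\ref{sec:sol} contains the solvers for the mixed method and for trusses.

\section{Preliminary}\label{sec:pre}
This section fixes the discretization and states the results that we use from the literature.

\subsection{Meshes and materials}
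Let $d\ge2$ and let $\mathcal T_H$ be a conforming, shape regular and quasi-uniform simplicial mesh in $\R^d$ with largest diameter $H$. Let $\Omega$ be the interior of the union of its simplices. We assume only that $\Omega$ is connected, so that any two simplices are joined by a chain through common faces. A face always has dimension $d-1$. An arbitrary set of boundary faces of $\mathcal T_H$ is \emph{clamped}, and tractions are prescribed on the others. If no face is clamped, we speak of the \emph{traction problem}.

Let $\mathcal T_h$ be a conforming, shape regular refinement of $\mathcal T_H$ with $N\geq16$ simplices. Both meshes are part of the input. We write $K$, $E$ for the simplices and faces of $\mathcal T_H$, and $T$, $F$ for those of $\mathcal T_h$. Their barycenters are $x_K,x_E,x_T,x_F$. Set
\[
h_T=\operatorname{diam}T,\qquad h_{\min}=\min_T h_T,\qquad \varrho=1+\log(H/h_{\min}).
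\]
The compliance tensor is
\[
\mathcal A\tau=\frac1{2\mu}\dev\tau+\frac1{d(2\mu+d\lambda)}(\tr\tau)I,
\]
where $\mu>0$ is constant on each $K$, and $\lambda\in[0,\infty]$ is constant on each $T$. We denote by $\mathbb S$ the symmetric matrices, by $\varepsilon$ the symmetric gradient, and by $\RM$ the rigid motions $x\mapsto c+Wx$ with $W$ skew. A rigid motion that vanishes on a face is zero.

Constants in $\lesssim$ and $\simeq$ depend only on $d$, the degree $k$ below, the shape regularity of both meshes and the quasi-uniformity of $\mathcal T_H$.

\subsection{Hybridizable elements}
Fix $k\ge1$ and put $\ell=\max(k-1,1)$. On the reference simplex, take the space $\Sigma^{\div}_{1,\phi}(T^{\rm R};\mathbb S)$ of~\cite{CH} if $k=1$, and the space $\Sigma^{\div}_{k,\psi}(T;\mathbb S)$ of~\cite{CH} if $k\ge2$. Map it to $\Sigma(T)\subset H(\div,T;\mathbb S)$ by $\tau=|\det J|^{-1}J\hat\tau J^{\intercal}$, where $J$ is the Jacobian of the affine map onto $T$. We use two properties, which are proved in~\cite[Sections 3.2, 4.4, 5.3, 5.4]{CH} and are preserved by this map.
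\begin{itemize}
\item[(E1)] The traction $\tau n$ lies in $\mathbb P_k(F;\R^d)$ on each face $F$. The moments of $\tau n$ against $\mathbb P_k(F;\R^d)$ and of $\tau$ against $\mathbb P_{\ell-1}(T;\mathbb S)$ are unisolvent for $\Sigma(T)$.
\item[(E2)] If $\tau\in\Sigma(T)$ and $\div\tau$ is orthogonal to $\mathbb P_\ell(T;\R^d)$, then $\div\tau=0$.
\end{itemize}

Let $\Sigma_h=\prod_T\Sigma(T)$, with the inner product $(\sigma,\tau)_\mu=((2\mu)^{-1}\sigma,\tau)_\Omega$. Let $M_h$ consist of the pairs $v=(v_0,v_b)$ with $v_0|_T\in\mathbb P_\ell(T;\R^d)$, $v_b|_F\in\mathbb P_k(F;\R^d)$, and $v_b=0$ on the clamped faces. A continuous piecewise linear field is identified with the pair formed by its values and its traces. Put $X_h=M_h/\RM$ for the traction problem, and $X_h=M_h$ otherwise. Define
\[
b(\tau,v)=\sum_Tb_T(\tau,v),\qquad b_T(\tau,v)=-(\div\tau,v_0)_T+(\tau n,v_b)_{\partial T}.
\]
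Given a load $f\in X_h'$, the hybridized method seeks $(\sigma_h,u_h)\in\Sigma_h\times X_h$ with
\begin{equation}\label{eq:method}
(\mathcal A\sigma_h,\tau)=b(\tau,u_h),\qquad b(\sigma_h,v)=\langle f,v\rangle\qquad\forall\,\tau\in\Sigma_h,\ v\in X_h.
\end{equation}
Define $D:X_h\to\Sigma_h$ and $D^*:\Sigma_h\to X_h'$ by $(Dv,\tau)_\mu=\langle D^*\tau,v\rangle=b(\tau,v)$. Both are applied element by element in $O(N)$ operations. The operator
\[
A_h=D^*D
\]
is the hybridized stiffness matrix for $\lambda=0$.

\subsection{Preconditioners}
We identify a symmetric operator $A:X\to X'$ with the form $A(x)=\langle Ax,x\rangle$, and write $\preceq$ for the order of forms. If $A$ is positive definite, an \emph{approximate inverse} of $A$ is a symmetric linear operator $Z$ with
\[
\tfrac12A^{-1}\preceq Z\preceq\tfrac32A^{-1}.
\]
To construct an operator means to produce a procedure that applies it. We count arithmetic operations and comparisons on real numbers. Locating a point in a uniform grid also counts as one operation; for a mesh it is a binary search. The symbol $\Theta(M)$ stands for a factor $\exp(C\sqrt{\log M\log\log M})=M^{o(1)}$, where $C$ may change from line to line.

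The next two lemmas are classical; see~\cite{AV} and~\cite{Xu}.

\begin{lemma}[Chebyshev iteration]\label{lem:cheb}
Let $A$ be positive definite, $\alpha A^{-1}\preceq B\preceq\beta A^{-1}$ with $\alpha>0$, and $0<\eta\le\frac12$. With $O(\sqrt{\beta/\alpha}\log(1/\eta))$ applications of $A$ and $B$, one can apply a symmetric operator $Z_\eta$ with $(1-\eta)A^{-1}\preceq Z_\eta\preceq(1+\eta)A^{-1}$.
\end{lemma}
\begin{proof}
Take $Z_\eta=\pi(BA)B$, where $1-t\pi(t)$ is a scaled Chebyshev polynomial that is bounded by $\eta$ on $[\alpha,\beta]$.
\end{proof}

\begin{lemma}[Auxiliary space]\label{lem:aux}
Let $A$ and $\bar A$ be positive definite on $X$ and $Y$, and let $R:Y\to X$ be linear. Suppose that $A(Ry)\le c_1\bar A(y)$ for all $y$, and that every $x$ equals $Ry$ for some $y$ with $\bar A(y)\le c_0A(x)$. Then $c_0^{-1}A^{-1}\preceq R\bar A^{-1}R^{\intercal}\preceq c_1A^{-1}$.
\end{lemma}
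\begin{proof}
The inverse of $R\bar A^{-1}R^{\intercal}$ is the form $x\mapsto\min\{\bar A(y):Ry=x\}$.
\end{proof}

\subsection{Graph Laplacians}
Graphs have positive edge weights $w_{uv}$ and may have multiple edges. The Laplacian of a graph is the form $L(y)=\sum_{uv}w_{uv}(y_u-y_v)^2$. If a node $o$ is distinguished as the \emph{ground}, the grounded Laplacian is the restriction of $L$ to $y_o=0$. It is positive definite when the graph is connected.

\begin{theorem}[\cite{KS,DKPRS}]\label{thm:lap}
There is an absolute constant $c$ with the following property. Given a connected graph with $m$ edges and $0<\delta<\frac12$, each of the following can be constructed with probability at least $1-\delta$ in $O(m\log^c(m/\delta))$ operations.
\begin{itemize}
\item[(i)] An approximate inverse of the grounded Laplacian, which is applied in $O(m\log^c(m/\delta))$ operations.
\item[(ii)] For a given nonempty set $C$ of nodes, a graph on $C$ with $O(|C|\log^c(m/\delta))$ edges whose Laplacian $\widetilde S$ satisfies $\frac12S\preceq\widetilde S\preceq2S$. Here $S(y)=\min\{L(z):z|_C=y\}$ is the Schur complement.
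\end{itemize}
\end{theorem}

Part (i) is the sparse approximate Cholesky factorization of Kyng and Sachdeva. Part (ii) is the approximate Schur complement algorithm of Durfee, Kyng, Peebles, Rao and Sachdeva. Bounds in expectation become worst case bounds by restarting runs that take too long. The operation counts do not depend on the weights.

\section{Networks of Rigid Motions}\label{sec:net}
We now construct the solver for the energy~\eqref{eq:intro}. No mesh appears in this section.

\subsection{Networks}
For $p\in\RM$, $x\in\R^d$ and $r>0$, let
\[
\|p\|_{x,r}^2=|p(x)|^2+r^2|\nabla p|^2,
\]
with the Frobenius norm of the constant matrix $\nabla p$. Put $\theta=2d+1$. Since $p(x)=p(y)+\nabla p\,(x-y)$, we have
\begin{align}
\|p\|_{x,r}^2&\le\theta\,\|p\|_{y,r}^2&&\text{if }|x-y|_\infty\le r,\label{eq:move}\\
\|p\|_{x,r}^2&\le\|p\|_{x,sr}^2\le s^2\|p\|_{x,r}^2&&\text{if }s\ge1.\label{eq:stiff}
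\end{align}

A \emph{network of scale $r$} is a connected graph on $V\cup\{o\}$ together with points $x_u\in\R^d$, $u\in V$, such that $|x_u-x_v|_\infty\le r$ for each edge between two nodes of $V$. The ground $o$ has no position. Each edge is written as $(u,v)$ with $u\in V$. The energy of the network is the positive definite form
\[
A(p)=\sum_{(u,v)}w_{uv}\|p_u-p_v\|_{x_u,r}^2,\qquad p\in\RM^V,\quad p_o=0.
\]
The weights and the density of the points are unrestricted. A network with $m$ edges has $|V|\le m$.

\begin{theorem}\label{thm:net}
Let $a>0$ and $M\ge16$. For a network with at most $M$ edges, an approximate inverse of $A$ can be constructed with probability at least $1-M^{-a}$ in $M\Theta(M)$ operations. It is applied in $M\Theta(M)$ operations. The constant in $\Theta$ depends only on $d$ and $a$.
\end{theorem}

In the proof, Theorem~\ref{thm:lap} is always used with $\delta=M^{-a-2}$. We first assume that all these calls succeed, and count them at the end. We write $\Lambda=C_0\log^{c+1}M$, with $C_0$ sufficiently large in terms of $d$ and $a$.

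\subsection{Elimination for scalar Laplacians}
Besides a sparse Schur complement, we need an extension of low energy.

\begin{lemma}\label{lem:elim}
Let $L$ be the grounded Laplacian of a graph on $U\sqcup C\sqcup\{o\}$ with $m\le M$ edges, in which each node of $U$ is joined by a path to $C\cup\{o\}$. Let $L_U$ be the restriction of $L$ to the vectors vanishing on $C$, and let $S(y)=\min\{L(z):z|_C=y\}$. In $\Lambda(m+|C|)$ operations one can construct
\begin{itemize}
\item[(a)] an approximate inverse $Z_U$ of $L_U$;
\item[(b)] a graph on $C\cup\{o\}$ with at most $\Lambda|C|$ edges whose grounded Laplacian satisfies $\frac12S\preceq\widetilde S\preceq2S$;
\item[(c)] a linear map $\mathcal H:\R^C\to\R^{U\cup C}$ with $(\mathcal Hy)|_C=y$ and $L(\mathcal Hy)\le2S(y)$.
\end{itemize}
Each of $Z_U$, $\mathcal H$ and $\mathcal H^{\intercal}$ is applied in $\Lambda(m+|C|)$ operations.
\end{lemma}
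\begin{proof}
We may assume $m\geq1$. Contract $C\cup\{o\}$ to a single ground node. The contracted graph is connected and its grounded Laplacian is $L_U$, so Theorem~\ref{thm:lap}(i) gives (a). For (b), apply Theorem~\ref{thm:lap}(ii) to each component of the original graph and its nodes in $C\cup\{o\}$. A component with only one such node contributes nothing to $S$ and is skipped.

For (c), compute a spanning tree of maximal weight in the contracted graph. In the original graph it is a forest, in which each node $u$ is joined to exactly one root $u^*\in C\cup\{o\}$. Put $(\mathcal H_0y)_u=y_{u^*}$, with $y_o=0$.

Consider an edge $uv$ with $u^*\ne v^*$. Together with the forest paths from $u$ to $u^*$ and from $v$ to $v^*$, it forms its fundamental cycle in the contracted graph. By maximality, all edges of these paths have weight at least $w_{uv}$. Thus $u^*$ and $v^*$ are joined by a path with at most $m$ edges, each of weight at least $w_{uv}$. For any extension $z$ of $y$, the Cauchy--Schwarz inequality gives $w_{uv}(y_{u^*}-y_{v^*})^2\le mL(z)$. Summing over the edges,
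\[
L(\mathcal H_0y)\le m^2S(y).
\]
Let $z_*$ be the minimizing extension and $e=\mathcal H_0y-z_*$. Then $e$ vanishes on $C$, $(L\mathcal H_0y)|_U=L_Ue$, and $L(e)=L(\mathcal H_0y)-S(y)\le m^2S(y)$. Apply Lemma~\ref{lem:cheb} to $L_U$ and $Z_U$ with $\eta=1/(2m)$, and define
\[
\mathcal Hy=\mathcal H_0y-Z_\eta\bigl((L\mathcal H_0y)|_U\bigr).
\]
Then $\mathcal Hy-z_*=(I-Z_\eta L_U)e$ vanishes on $C$, and hence
\[
L(\mathcal Hy)=S(y)+L_U\bigl((I-Z_\eta L_U)e\bigr)\le S(y)+\eta^2m^2S(y)\le2S(y).
\]
Applying $\mathcal H$ or its transpose takes $O(\log(2m))$ applications of $Z_U$ and $L$.
\end{proof}

\subsection{Stiffening and coarsening}
The following lemma is the central step. We allow the empty network, with $V=\emptyset$.

\begin{lemma}\label{lem:coarse}
Let $s\ge2$ be an integer and let $A$ be the energy of a network of scale $r$ with $1\le m\le M$ edges. In $O(\Lambda m+s)$ operations one can construct a network of scale $sr$ with at most $3d\Lambda m/s$ edges and with the following property. If $Z'$ is an approximate inverse of its energy $A'$, then an approximate inverse of $A$ is applied with $O(s)$ applications of $Z'$ and $O(s\Lambda m)$ further operations.
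\end{lemma}
\begin{proof}
\emph{Step 1: the grid.} For $t\in\{0,\ldots,s-1\}$, partition $\R^d$ into the cubes
\[
r\bigl(t(1,\ldots,1)+s\,j+[0,s)^d\bigr),\qquad j\in\mathbb Z^d.
\]
Call an edge \emph{cut} if its ends belong to $V$ and lie in different cubes. In each coordinate, the half-open interval between the two ends contains at most one point of $r\mathbb Z$. So an edge is cut for at most $d$ values of $t$. By counting, we find a $t$ for which at most $dm/s$ edges are cut, and we fix it.

Let $C$ be the set of ends of the cut edges, so that $|C|\le2dm/s$, and let $U=V\setminus C$. For a cube $Q$ with center $z_Q$, consider the graph formed by the nodes in $Q$, the ground, and the uncut edges $(u,v)$ with $x_u\in Q$. Let $L_Q$ be its grounded Laplacian. A path from a node of $U$ to $o$ uses no cut edge before it first meets $C\cup\{o\}$. Hence Lemma~\ref{lem:elim} applies in each cube that contains a node, and gives $S_Q$, $\widetilde S_Q$, $Z_Q$ and $\mathcal H_Q$.

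\emph{Step 2: the stiffened energy.} Define
\[
\widehat A(p)=\sum_Q\ \sum_{\substack{(u,v)\text{ uncut}\\x_u\in Q}}w_{uv}\|p_u-p_v\|_{z_Q,sr}^2+\sum_{(u,v)\text{ cut}}w_{uv}\|p_u-p_v\|_{x_u,sr}^2.
\]
By \eqref{eq:stiff}, and by \eqref{eq:move} at the scale $sr$,
\begin{equation}\label{eq:hat}
\theta^{-1}A\preceq\widehat A\preceq\theta s^2A.
\end{equation}
All terms belonging to $Q$ involve the same norm on $\RM$. In a basis that is orthonormal for this norm, their sum consists of $\dim\RM$ independent copies of $L_Q$. Every statement of Lemma~\ref{lem:elim} therefore holds for this sum, coefficient by coefficient.

The cut edges involve only nodes of $C$. Thus the operators $Z_Q$ give an approximate inverse $\widehat Z_U$ of the restriction of $\widehat A$ to $\RM^U$. Moreover,
\[
\widehat S(q):=\min\{\widehat A(p):p|_C=q\}
\]
is the sum of the copies of the forms $S_Q$ and of the terms of the cut edges. The operators $\mathcal H_Q$ give an extension $\mathcal H:\RM^C\to\RM^V$ with
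\begin{equation}\label{eq:ext}
\widehat A(\mathcal Hq)\le2\widehat S(q).
\end{equation}

\emph{Step 3: the coarse network.} Take the nodes $C\cup\{o\}$, with the old positions. As edges, take the cut edges and the edges of all graphs $\widetilde S_Q$, with their weights. There are at most $dm/s+\Lambda|C|\le3d\Lambda m/s$ of them. The ends of an edge that avoids $o$ are at distance at most $sr$ in the maximum norm. Let $A'$ be the corresponding energy at the scale $sr$. Replacing $S_Q$ by $\widetilde S_Q$, and then moving each norm from $z_Q$ to $x_u$ by \eqref{eq:move}, we obtain
\begin{equation}\label{eq:prime}
(2\theta)^{-1}\widehat S\preceq A'\preceq2\theta\widehat S.
\end{equation}
In particular $A'$ is positive definite, so the new graph is connected. It is a network of scale $sr$.

\emph{Step 4: the preconditioner.} We use Lemma~\ref{lem:aux} for $\widehat A$, with
\[
Y=\RM^U\times\RM^C,\qquad R(p',q)=p'+\mathcal Hq,\qquad\bar A(p',q)=\widehat A(p')+A'(q).
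\]
By \eqref{eq:ext} and \eqref{eq:prime},
\[
\widehat A(p'+\mathcal Hq)\le2\widehat A(p')+4\widehat S(q)\le8\theta\bar A(p',q).
\]
Conversely, given $p$, put $q=p|_C$ and $p'=p-\mathcal Hq$. As $\widehat S(q)\le\widehat A(p)$, we have $A'(q)\le2\theta\widehat A(p)$ and $\widehat A(p')\le6\widehat A(p)$. Hence $\bar A(p',q)\le4\theta\widehat A(p)$. Therefore $B=\widehat Z_U+\mathcal HZ'\mathcal H^{\intercal}$ satisfies $(8\theta)^{-1}\widehat A^{-1}\preceq B\preceq12\theta\widehat A^{-1}$. By \eqref{eq:hat},
\[
(8\theta^2s^2)^{-1}A^{-1}\preceq B\preceq12\theta^2A^{-1}.
\]
One application of $B$ takes one application of $Z'$ and $O(\Lambda m)$ operations. Lemma~\ref{lem:cheb} with $\eta=\frac12$ completes the proof.
\end{proof}

\subsection{The recursion}
\begin{proof}[Proof of Theorem~\ref{thm:net}]
Put
\[
\xi=\sqrt{\log M\log\log M},\qquad\Lambda_1=3d\Lambda,\qquad s=\lceil\Lambda_1e^{\xi}\rceil.
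\]
Apply Lemma~\ref{lem:coarse} repeatedly. The $j$th network has
\[
m_j\le M(\Lambda_1/s)^j\le Me^{-j\xi}
\]
edges, so it is empty for $j>j_*:=\lfloor\log M/\xi\rfloor$. In particular $\sum_jm_j\le2M$. The construction costs $O(\Lambda M+s(j_*+1))$ operations. It calls Theorem~\ref{thm:lap} at most $2\sum_jm_j\le M^2$ times, so all calls succeed with probability at least $1-M^{-a}$.

Starting from the empty network, Lemma~\ref{lem:coarse} gives an approximate inverse on each level. Its cost $t_j$ satisfies $t_j\le C_1s(\Lambda m_j+t_{j+1})$, with $C_1=C_1(d)\geq1$ and $t_{j_*+1}=0$. Consequently
\[
t_0\le\sum_{j=0}^{j_*}(C_1s)^{j+1}\Lambda M\Bigl(\frac{\Lambda_1}{s}\Bigr)^j\le sM\sum_{j=0}^{j_*}(C_1\Lambda_1)^{j+1}.
\]
Finally, $\log(C_1\Lambda_1)=O(\log\log M)$ and $j_*\log\log M\le\xi$. Both $s$ and the last sum are therefore $e^{O(\xi)}$.
\end{proof}

\begin{remark}\rm
The proof uses only \eqref{eq:move} and \eqref{eq:stiff}, so $\RM$ may be replaced by any space of affine maps. The degree one is essential to the argument. It makes the square root of the loss in \eqref{eq:stiff} equal to the gain from the grid.
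\end{remark}

\section{The Hybridized System}\label{sec:hyb}
In this section, we precondition $A_h$ by a scalar Laplacian on $\mathcal T_h$ and a network on $\mathcal T_H$. Korn's inequality is used only on single simplices.

\subsection{Local seminorms}
For a pair $v=(v_0,v_b)$ on $T$, define
\begin{gather*}
\vertiii{v}_T^2=h_T^{-2}\|v_0\|_T^2+h_T^{-1}\|v_b\|_{\partial T}^2,\\
|v|_{\varepsilon,T}=\min_{p\in\RM}\vertiii{v-p}_T,\qquad|v|_{1,T}=\min_{c\in\R^d}\vertiii{v-c}_T.
\end{gather*}
Then $|v|_{\varepsilon,T}\le|v|_{1,T}$. We write $|v|_{\varepsilon,K}^2$ and $|v|_{1,K}^2$ for the sums of the squares over $T\subset K$.

\begin{lemma}\label{lem:local}
We have $A_h(v)\simeq\sum_K\mu_K|v|_{\varepsilon,K}^2$. In particular, $A_h$ is positive definite on $X_h$.
\end{lemma}
\begin{proof}
By definition, $A_h(v)=\sum_T2\mu_T\sup_{\tau\in\Sigma(T)}b_T(\tau,v)^2/\|\tau\|_T^2$. Integration by parts gives
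\[
b_T(\tau,v)=(\tau,\varepsilon(v_0))_T+(\tau n,v_b-v_0)_{\partial T}.
\]
By (E1), this vanishes for all $\tau$ exactly when $v_0$ is a rigid motion and $v_b=v_0$ on $\partial T$. On the reference simplex, $\sup_\tau b_T(\tau,v)/\|\tau\|_T$ and $|v|_{\varepsilon,T}$ are thus seminorms on a finite dimensional space with the same kernel, and they are equivalent. The substitution $v=J^{-\intercal}\hat v$ preserves $b_T$ and $\RM$, and multiplies both seminorms by factors comparable to $h_T^{d/2-2}$. This proves the equivalence. If $A_h(v)=0$, the rigid motions on neighboring simplices agree on a face. Then $v$ is one global rigid motion, which is zero if some face is clamped.
\end{proof}

The next lemma is a discrete Korn inequality. Its proof by nodal averaging follows~\cite{Brenner}.

\begin{lemma}\label{lem:korn}
For $v\in M_h$ and $K\in\mathcal T_H$, there is $p_K\in\RM$ such that
\[
|v-p_K|_{1,K}^2+H^{-1}\|v_b-p_K\|_{\partial K}^2\lesssim|v|_{\varepsilon,K}^2.
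\]
\end{lemma}
\begin{proof}
Let $p_T$ attain the minimum in $|v|_{\varepsilon,T}$. If $T,T'\subset K$ share a face $F$, comparison with $v_b$ and scaling give, for each vertex $z$ of $F$,
\[
h_T^{d-2}|p_T(z)-p_{T'}(z)|^2\lesssim h_T^{-1}\|p_T-p_{T'}\|_F^2\lesssim|v|_{\varepsilon,T}^2+|v|_{\varepsilon,T'}^2.
\]
For each vertex $z\in K$ of $\mathcal T_h$, choose a simplex $T(z)\subset K$ containing it. Let $\tilde v$ be continuous and piecewise linear on $K$, with $\tilde v(z)=p_{T(z)}(z)$. Since $K$ is convex, the simplices in $K$ around $z$ are connected through faces containing $z$. Their number is bounded and their sizes are comparable. Hence $\sum_{T\subset K}\vertiii{\tilde v-p_T}_T^2\lesssim|v|_{\varepsilon,K}^2$. With an inverse inequality, we get
\begin{equation}\label{eq:avg}
\sum_{T\subset K}\vertiii{v-\tilde v}_T^2+\|\varepsilon(\tilde v)\|_K^2\lesssim|v|_{\varepsilon,K}^2.
\end{equation}
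The Korn and trace inequalities on the shape regular simplex $K$ provide $p_K\in\RM$ with
\[
\|\nabla(\tilde v-p_K)\|_K^2+H^{-1}\|\tilde v-p_K\|_{\partial K}^2\lesssim\|\varepsilon(\tilde v)\|_K^2.
\]
As $|\tilde v-p_K|_{1,T}\lesssim\|\nabla(\tilde v-p_K)\|_T$ and $h_T\le H$, the claim follows from \eqref{eq:avg} and the triangle inequality.
\end{proof}

\subsection{The network on the coarse mesh}
Attach a rigid motion $q_K$ to each $K$ and a rigid motion $q_E$ to each $E$, with $q_E=0$ on the clamped faces. Define
\[
A_H(q)=\sum_K\sum_{E\subset\partial K}\mu_KH^{d-2}\|q_K-q_E\|_{x_K,H}^2.
\]
If some face is clamped, this is the energy of a network of scale $H$ with at most $(d+1)N$ edges. Its nodes are the barycenters, and the clamped faces are merged into the ground. Since a rigid motion is determined by its values on a face, scaling gives
\begin{equation}\label{eq:face}
H^{d-2}\|p\|_{x_K,H}^2\simeq H^{-1}\|p\|_E^2,\qquad p\in\RM,\quad E\subset\partial K.
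\end{equation}

Let $\zeta_E$ be the barycentric coordinate of $K$ that vanishes on $E$, and let $\mathcal S_K$ be the union of the $(d-2)$-dimensional subsimplices of $K$. On $K\setminus\mathcal S_K$ define
\[
\vartheta_{K,E}=\max\Bigl\{0,\ 1-\frac{\zeta_E}{\min_{E'\ne E}\zeta_{E'}}\Bigr\},
\]
with the value zero where the denominator vanishes. This function is supported in the simplex of the barycentric refinement with base $E$. It equals one on $E$ and zero on the other faces. Where it is positive, the denominator is the second smallest barycentric coordinate, which is comparable to $\dist(x,\mathcal S_K)/H$. Hence
\begin{equation}\label{eq:cutoff}
0\le\vartheta_{K,E}\le1,\qquad|\nabla\vartheta_{K,E}(x)|\lesssim\dist(x,\mathcal S_K)^{-1}.
\end{equation}

On a fine simplex or face contained in $K$, with barycenter $x_*$, let $\mathcal Iq$ be the rigid motion
\[
q_K+\sum_{E\subset\partial K}\vartheta_{K,E}(x_*)\,(q_E-q_K).
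\]
On a fine face contained in $E$ this is $q_E$, from either side. So $\mathcal Iq\in M_h$ is well defined, and $\mathcal I$ and its transpose are applied in $O(N)$ operations.

\begin{lemma}\label{lem:prol}
For each $K$,
\[
|\mathcal Iq-q_K|_{1,K}^2\lesssim\varrho\sum_{E\subset\partial K}H^{d-2}\|q_K-q_E\|_{x_K,H}^2.
\]
\end{lemma}
\begin{proof}
It suffices to treat one face $E$. Put $p=q_E-q_K$, $\vartheta=\vartheta_{K,E}$ and $d_T=\dist(T,\mathcal S_K)$. By \eqref{eq:cutoff}, the oscillation of $\vartheta$ on $T$ is $\lesssim h_T/(h_T+d_T)$. Also $h_T+d_T\le2H$. For $x\in T$, and for $x_*$ the barycenter of $T$ or of one of its faces, we obtain
\[
|\vartheta(x_*)p(x)-\vartheta(x_T)p(x_T)|\lesssim\frac{h_T}{h_T+d_T}\,\|p\|_{x_K,H}.
\]
The contribution of $E$ to $|\mathcal Iq-q_K|_{1,T}^2$ is therefore $\lesssim h_T^d(h_T+d_T)^{-2}\|p\|_{x_K,H}^2$. The points of $K$ within distance $t$ of $\mathcal S_K$ have measure $\lesssim t^2H^{d-2}$, so
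\[
\sum_{T\subset K}\frac{h_T^d}{(h_T+d_T)^2}\lesssim\int_K\frac{\mathrm dx}{(h_{\min}+\dist(x,\mathcal S_K))^2}\lesssim\varrho H^{d-2}.\qedhere
\]
\end{proof}

\subsection{An approximate inverse}
\begin{theorem}\label{thm:hyb}
For each fixed $a>0$, an approximate inverse of $A_h$ can be constructed with probability at least $1-N^{-a}$ in $N\Theta(N)$ operations. It is applied in $\sqrt\varrho\,N\Theta(N)$ operations. The constant in $\Theta$ is independent of $\Omega$, of $\mu$, and of the set of clamped faces.
\end{theorem}
\begin{proof}
Assume first that some face is clamped. Let $\bar v_T$ and $\bar v_F$ be the means of $v_0$ on $T$ and of $v_b$ on $F$, and define
\[
L_h(v)=\sum_T\mu_T\Bigl(h_T^{-2}\|v_0-\bar v_T\|_T^2+\sum_{F\subset\partial T}\bigl(h_T^{-1}\|v_b-\bar v_F\|_F^2+h_T^{d-2}|\bar v_T-\bar v_F|^2\bigr)\Bigr).
\]
Orthogonality and scaling give $L_h(v)\simeq\sum_K\mu_K|v|_{1,K}^2$. The form $L_h$ is the direct sum of a block diagonal form on the parts of mean zero and of $d$ copies of the grounded Laplacian of a connected graph. Theorem~\ref{thm:lap}(i) gives an approximate inverse $Z_L$ of $L_h$. Theorem~\ref{thm:net}, with $M=(d+1)N$, gives an approximate inverse $Z_H$ of $A_H$.

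We use Lemma~\ref{lem:aux} with
\[
R(v',q)=v'+\mathcal Iq,\qquad\bar A(v',q)=L_h(v')+\varrho A_H(q).
\]
Since $|\mathcal Iq|_{\varepsilon,K}\le|\mathcal Iq-q_K|_{1,K}$, Lemmas~\ref{lem:local} and~\ref{lem:prol} yield
\[
A_h(v'+\mathcal Iq)\lesssim L_h(v')+\varrho A_H(q).
\]
Conversely, let $v\in M_h$. Take $q_K=p_K$ from Lemma~\ref{lem:korn}, and let $q_E$ be the $L^2(E)$-projection of $v_b$ onto the rigid motions. Then $q_E=0$ on the clamped faces, and $\|q_E-q_K\|_E\le\|v_b-p_K\|_E$. By \eqref{eq:face} and Lemma~\ref{lem:korn},
\[
\sum_{E\subset\partial K}H^{d-2}\|q_K-q_E\|_{x_K,H}^2\lesssim|v|_{\varepsilon,K}^2.
\]
For $v'=v-\mathcal Iq$, Lemmas~\ref{lem:korn} and~\ref{lem:prol} now give
\[
|v'|_{1,K}^2\le2|v-p_K|_{1,K}^2+2|\mathcal Iq-q_K|_{1,K}^2\lesssim\varrho\,|v|_{\varepsilon,K}^2.
\]
Both estimates involve only one coarse simplex. We may thus multiply them by $\mu_K$ and sum, whatever the jumps of $\mu$ are, to get $\bar A(v',q)\lesssim\varrho A_h(v)$. It follows that
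\[
\varrho^{-1}A_h^{-1}\lesssim Z_L+\varrho^{-1}\mathcal IZ_H\mathcal I^{\intercal}\lesssim A_h^{-1},
\]
and Lemma~\ref{lem:cheb} finishes this case.

For the traction problem, impose $q_{E_0}=0$ on one coarse face and $\bar v'_{F_0}=0$ on one fine face. These faces serve as the grounds. Regard $R$ as a map into $X_h=M_h/\RM$. The decomposition above meets the two constraints after we subtract one rigid motion from all entries of $q$ and a constant from $v'$. This changes neither $\bar A(v',q)$ nor the class of $v'+\mathcal Iq$, so the same proof applies.
\end{proof}

\section{Solution of the Linear Elasticity Equation}\label{sec:sol}
We apply the results above first to the mixed method and then to trusses.

\subsection{The mixed method}
Let $\gamma\ge1$ be a known constant such that
\begin{equation}\label{eq:gamma}
\|\tau\|_\mu^2\le\gamma\,(\mathcal A\tau,\tau)\qquad\forall\,\tau\in\ker D^*.
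\end{equation}

\begin{lemma}\label{lem:gamma}
If $\lambda$ is finite, \eqref{eq:gamma} holds with $\gamma=\max_\Omega(1+d\lambda/(2\mu))$. For the traction problem, it holds with $\gamma=d\,\mu_{\max}/\mu_{\min}$ for all $\lambda\in[0,\infty]$.
\end{lemma}
\begin{proof}
The eigenvalues of $\mathcal A$ are $1/(2\mu)$ and $1/(2\mu+d\lambda)$, which proves the first claim. For the second, let $D^*\tau=0$. By (E1) and (E2), $\tau$ is divergence free on each simplex, $\tau n$ has no jumps, and $\tau n=0$ on the boundary. The extension of $\tau$ by zero is thus divergence free in $\R^d$. Its Fourier transform satisfies $\mathcal F\tau(y)\,y=0$, so $|\tr\mathcal F\tau|^2\le(d-1)|\mathcal F\tau|^2$. Hence $\|\dev\tau\|^2\ge\|\tau\|^2/d$, and
\[
(\mathcal A\tau,\tau)\ge\frac{\|\dev\tau\|^2}{2\mu_{\max}}\ge\frac{\mu_{\min}}{d\,\mu_{\max}}\|\tau\|_\mu^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
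Assume \eqref{eq:gamma} and fix $a>0$. Then \eqref{eq:method} has a unique solution. After a randomized setup, which succeeds with probability at least $1-N^{-a}$, one can compute for every load $f$ and every $0<\epsilon\le\frac12$ a pair $(\tilde\sigma,\tilde u)$ with
\[
\|\sigma_h-\tilde\sigma\|_\mu+\|D(u_h-\tilde u)\|_\mu\le\epsilon\,\|\sigma_h\|_\mu.
\]
The number of operations, including the setup, is at most
\[
N\,\Theta(N)\,\sqrt{\varrho\gamma}\,\log^2(\gamma/\epsilon).
\]
The constant in $\Theta$ depends only on $d$, $k$, $a$, the shape regularity of the two meshes, and the quasi-uniformity of $\mathcal T_H$.
\end{theorem}
\begin{proof}
Norms and adjoints on $\Sigma_h$ refer to $(\cdot,\cdot)_\mu$. Define $G$ elementwise by $(G\sigma,\tau)_\mu=(\mathcal A\sigma,\tau)$, so that $0\preceq G\preceq I$. Then \eqref{eq:method} reads
\[
G\sigma_h=Du_h,\qquad D^*\sigma_h=f.
\]
It is uniquely solvable by \eqref{eq:gamma} and the injectivity of $D$. The orthogonal projection onto $\ker D^*$ is $P=I-DA_h^{-1}D^*$, and $PG\sigma_h=0$. By \eqref{eq:gamma}, the self-adjoint operator $W=PGP+I-P$ has its spectrum in $[1/\gamma,1]$.

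Put $\eta=\epsilon/(16\gamma)$. Theorem~\ref{thm:hyb} and Lemma~\ref{lem:cheb} provide $Z_\eta$ between $(1-\eta)A_h^{-1}$ and $(1+\eta)A_h^{-1}$, at a cost of $\sqrt\varrho\,N\Theta(N)\log(1/\eta)$ operations per application. Define
\[
\widetilde P=I-DZ_\eta D^*,\qquad\widetilde W=\widetilde PG\widetilde P+I-\widetilde P,\qquad g=(I-\widetilde PG)DZ_\eta f.
\]
The two operators are self-adjoint, $\|\widetilde P-P\|\le\eta$, and $\|\widetilde W-W\|\le4\eta$. So the spectrum of $\widetilde W$ lies in $[1/(2\gamma),2]$. Since $DZ_\eta f=(I-\widetilde P)\sigma_h$, we have
\[
\widetilde W\sigma_h-g=\widetilde PG\sigma_h=(\widetilde P-P)G\sigma_h.
\]
Therefore $\|\sigma_h-\widetilde W^{-1}g\|_\mu\le2\gamma\eta\|\sigma_h\|_\mu=\frac\epsilon8\|\sigma_h\|_\mu$.

With $O(\sqrt\gamma\log(1/\epsilon))$ Chebyshev steps for $\widetilde W$, we compute $\tilde\sigma$ such that $\|\tilde\sigma-\widetilde W^{-1}g\|_\mu\le\frac\epsilon8\|\widetilde W^{-1}g\|_\mu$. Then $\|\sigma_h-\tilde\sigma\|_\mu\le\frac\epsilon3\|\sigma_h\|_\mu$. Finally, let $\tilde u=Z_\eta D^*G\tilde\sigma$. From $Du_h=(I-P)G\sigma_h$ and $D\tilde u=(I-\widetilde P)G\tilde\sigma$,
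\[
\|D(u_h-\tilde u)\|_\mu\le\eta\|\sigma_h\|_\mu+(1+\eta)\|\sigma_h-\tilde\sigma\|_\mu\le\tfrac\epsilon2\|\sigma_h\|_\mu.
\]
Each Chebyshev step uses $Z_\eta$ a bounded number of times, which gives the operation count.
\end{proof}

\begin{remark}\rm
Two restrictions remain. First, $\mathcal T_H$ must be quasi-uniform, although it may be as fine as $\mathcal T_h$. A strongly graded mesh of an arbitrary domain can contain very narrow necks. These act as hinges, and we do not know an almost linear bound in that case. Second, for nearly incompressible materials with clamped faces or large jumps of $\mu$, the constant $\gamma$ may be large, and we have not removed the dependence on it.
\end{remark}

\subsection{Trusses}
Let $\mathcal T_h=\mathcal T_H$. As in~\cite{DS,KPSZ}, assume that the mesh is \emph{stiffly connected}: in addition to the mesh itself, the simplices around each vertex are connected through faces. Place a bar of stiffness $\kappa_{zz'}\simeq1$ on each edge $zz'$. The energy of the vertex displacements $u=(u_z)$ is
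\[
A_{\rm tr}(u)=\sum_{zz'}\kappa_{zz'}\frac{\bigl((u_z-u_{z'})\cdot(z-z')\bigr)^2}{|z-z'|^2}.
\]

\begin{corollary}\label{cor:truss}
In every fixed dimension, a linear system with the matrix $A_{\rm tr}$ and a load vanishing on $\RM$ can be solved to relative accuracy $\epsilon\le\frac12$ in the energy norm in $N\Theta(N)\log(1/\epsilon)$ operations, with probability at least $1-N^{-a}$. The same holds for the traction problem with continuous linear elements and an elasticity tensor with uniform upper and lower bounds.
\end{corollary}
\begin{proof}
The elongations of the edges of a simplex determine its strain, and each edge lies in boundedly many simplices. Hence
\begin{equation}\label{eq:truss}
A_{\rm tr}(u)\simeq\sum_T\min_{p\in\RM}\sum_{z\in T}|u_z-p(z)|^2.
\end{equation}
The energy of the linear elements, divided by $H^{d-2}$, satisfies the same equivalence. Let
\[
A(q)=\sum_{T\cap T'\text{ a face}}\|q_T-q_{T'}\|_{x_T,2H}^2.
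\]
With one simplex $T_0$ taken as the ground, this is the energy of a network of scale $2H$. For each vertex $z$ choose $T(z)\ni z$, and put $(\mathcal Jq)_z=q_{T(z)}(z)$. Take $p=q_T$ in \eqref{eq:truss} and use the chains of simplices around each vertex. This gives
\[
A_{\rm tr}(u'+\mathcal Jq)\lesssim\sum_z|u'_z|^2+A(q).
\]
Conversely, given $u$, let $q_T$ be the minimizers in \eqref{eq:truss}. After subtracting a rigid motion from $u$, we have $q_{T_0}=0$. Comparing $q_T$ and $q_{T'}$ with $u$ at the vertices of their common face, and using \eqref{eq:face}, we get $A(q)\lesssim A_{\rm tr}(u)$. Also $u'=u-\mathcal Jq$ satisfies $\sum_z|u'_z|^2\lesssim A_{\rm tr}(u)$. By Lemma~\ref{lem:aux}, $I+\mathcal JA^{-1}\mathcal J^{\intercal}\simeq A_{\rm tr}^{-1}$ on the quotient by $\RM$. Theorem~\ref{thm:net} and Lemma~\ref{lem:cheb} conclude the proof.
\end{proof}

\begin{remark}\rm
Corollary~\ref{cor:truss} assumes comparable stiffnesses, whereas Theorem~\ref{thm:hyb} does not. With vertex DoFs, two stiff simplices that share only a vertex in a soft material form a hinge, which transmits force but almost no moment. The edges of a network transmit both. The hybridizable elements have no such coupling, and this is why their systems reduce to networks for every $\mu$.
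\end{remark}

\begin{thebibliography}{99}
\bibitem{AB} D.~N. Arnold and F.~Brezzi. Mixed and nonconforming finite element methods: implementation, postprocessing and error estimates. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.}, 19:7--32, 1985.
\bibitem{ADG} D.~N. Arnold, J.~Douglas, Jr., and C.~P. Gupta. A family of higher order mixed finite element methods for plane elasticity. \emph{Numer. Math.}, 45:1--22, 1984.
\bibitem{AV} O.~Axelsson and P.~S. Vassilevski. Algebraic multilevel preconditioning methods. I. \emph{Numer. Math.}, 56:157--177, 1989.
\bibitem{BHV} E.~G. Boman, B.~Hendrickson, and S.~Vavasis. Solving elliptic finite element systems in near-linear time with support preconditioners. \emph{SIAM J. Numer. Anal.}, 46:3264--3284, 2008.
\bibitem{Brenner} S.~C. Brenner. Korn's inequalities for piecewise $H^1$ vector fields. \emph{Math. Comp.}, 73:1067--1087, 2004.
\bibitem{CHH} L.~Chen, J.~Hu, and X.~Huang. Fast auxiliary space preconditioners for linear elasticity in mixed form. \emph{Math. Comp.}, 87:1601--1633, 2018.
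\bibitem{CH} L.~Chen and X.~Huang. Hybridizable symmetric stress elements on the barycentric refinement in arbitrary dimensions. arXiv:2501.02691, 2025.
\bibitem{Cohen} M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~B. Rao, A.~Sidford, and A.~Vladu. Almost-linear-time algorithms for Markov chains and new spectral primitives for directed graphs. In \emph{Proc. STOC}, 2017.
\bibitem{DS} S.~I. Daitch and D.~A. Spielman. Support-graph preconditioners for 2-dimensional trusses. arXiv:cs/0703119, 2007.
\bibitem{DKPRS} D.~Durfee, R.~Kyng, J.~Peebles, A.~B. Rao, and S.~Sachdeva. Sampling random spanning trees faster than matrix multiplication. In \emph{Proc. STOC}, 2017.
\bibitem{GWX} S.~Gong, S.~Wu, and J.~Xu. New hybridized mixed methods for linear elasticity and optimal multilevel solvers. \emph{Numer. Math.}, 141:569--604, 2019.
\bibitem{GGL} J.~Gopalakrishnan, J.~Guzm\'an, and J.~J. Lee. The Johnson--K\v{r}\'{\i}\v{z}ek--Mercier elasticity element in higher dimensions. arXiv:2403.13189, 2024.
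\bibitem{GH} J.~Guzm\'an and X.~Huang. Low-regularity finite element elasticity complexes with hybridizable stresses on tetrahedral Alfeld splits. arXiv:2607.01933, 2026.
\bibitem{HM} D.~S. Hochbaum and W.~Maass. Approximation schemes for covering and packing problems in image processing and VLSI. \emph{J. ACM}, 32:130--136, 1985.
\bibitem{JM} C.~Johnson and B.~Mercier. Some equilibrium finite element methods for two-dimensional elasticity problems. \emph{Numer. Math.}, 30:103--116, 1978.
\bibitem{Krizek} M.~K\v{r}\'{\i}\v{z}ek. An equilibrium finite element method in three-dimensional elasticity. \emph{Apl. Mat.}, 27:46--75, 1982.
\bibitem{KLPSS} R.~Kyng, Y.~T. Lee, R.~Peng, S.~Sachdeva, and D.~A. Spielman. Sparsified Cholesky and multigrid solvers for connection Laplacians. In \emph{Proc. STOC}, 2016.
\bibitem{KPSZ} R.~Kyng, R.~Peng, R.~Schwieterman, and P.~Zhang. Incomplete nested dissection. In \emph{Proc. STOC}, 2018.
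\bibitem{KS} R.~Kyng and S.~Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. In \emph{Proc. FOCS}, 2016.
\bibitem{KZ} R.~Kyng and P.~Zhang. Hardness results for structured linear systems. In \emph{Proc. FOCS}, 2017.
\bibitem{LRT} R.~J. Lipton, D.~J. Rose, and R.~E. Tarjan. Generalized nested dissection. \emph{SIAM J. Numer. Anal.}, 16:346--358, 1979.
\bibitem{MTTV} G.~L. Miller, S.-H. Teng, W.~Thurston, and S.~A. Vavasis. Geometric separators for finite-element meshes. \emph{SIAM J. Sci. Comput.}, 19:364--386, 1998.
\bibitem{ShT} G.~Shklarski and S.~Toledo. Rigidity in finite-element matrices: sufficient conditions for the rigidity of structures and substructures. \emph{SIAM J. Matrix Anal. Appl.}, 30:7--40, 2008.
\bibitem{ST} D.~A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM J. Matrix Anal. Appl.}, 35:835--885, 2014.
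\bibitem{GenEO} N.~Spillane, V.~Dolean, P.~Hauret, F.~Nataf, C.~Pechstein, and R.~Scheichl. Abstract robust coarse spaces for systems of PDEs via generalized eigenproblems in the overlaps. \emph{Numer.\ Math.}, 126:741--770, 2014.
\bibitem{TW} A.~Toselli and O.~Widlund. \emph{Domain Decomposition Methods: Algorithms and Theory}. Springer, 2005.
\bibitem{Xu} J.~Xu. The auxiliary space method and optimal multigrid preconditioning techniques for unstructured grids. \emph{Computing}, 56:215--235, 1996.
\end{thebibliography}

\end{document}
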